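\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\Lb}{\underline L}
\newcommand{\step}[2]{\par\medskip\noindent{\bf step #1} #2\par\smallskip}

\title[Universality of smooth blow up]{Universality of smooth blow up for the critical equivariant Wave Maps with $k\ge2$ and Yang-Mills problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the finite time singularities generated by smooth finite energy data for the energy critical $k$-equivariant Wave Maps into $\mathbb S^2$, $k\ge 2$, and for the equivariant Yang-Mills equation in dimension $4+1$. The widest bubble always concentrates at the rate that Rapha\"el and Rodnianski found for an open set of data. If there are several bubbles, their signs alternate and the inner scales obey universal laws as well. Nothing is assumed on the size of the data or on the number of bubbles.
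\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the formation of singularities for
\begin{equation}\label{eq}
\pa_t^2u-\pa_r^2u-\frac{\pa_ru}{r}+k^2\frac{f(u)}{r^2}=0,\qquad f=gg',\qquad (u,\pa_tu)|_{t=0}=(u_0,u_1),
\end{equation}
in the two cases
$$
\text{(WM)}\quad g(u)=\sin u,\ \ k\in\mathbb N^*,\qquad\qquad \text{(YM)}\quad g(u)=\tfrac12(1-u^2),\ \ k=2 .
$$
In the first case $u$ is the polar angle of a $k$-equivariant wave map $\RR^{2+1}\to\mathbb S^2$. In the second it describes an equivariant $SO(4)$ Yang-Mills connection on $\RR^{4+1}$. The flow conserves the scale invariant energy
$$\int_0^\infty\Big((\pa_tu)^2+(\pa_ru)^2+k^2\frac{g(u)^2}{r^2}\Big)r\,dr .$$
The zeros of $g$ are called vacua; $f=0$ and $f'=1$ there. The nonconstant static solutions of finite energy are the dilates of the \emph{bubbles}
$$
\cQ(r)=m\pi\pm2\arctan(r^k),\ m\in\mathbb Z,\ \text{ for (WM)},\qquad \cQ(r)=\pm\frac{1-r^2}{1+r^2}\ \text{ for (YM)}.
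$$
A bubble has sign $\iota=1$ if it increases and $\iota=-1$ if it decreases. As $r\to0$ and $r\to\infty$ respectively,
\begin{equation}\label{tails}
\cQ=\cQ(0)+2\iota r^k+O(r^{2k}),\qquad \cQ=\cQ(\infty)-2\iota r^{-k}+O(r^{-2k}).
\end{equation}

Since the works \cite{CT,ST,Struwe}, singularities are known to arise only through the concentration of bubbles. After the sequential results of \cite{Cote15,JiaKenig}, the complete soliton resolution was obtained by Duyckaerts, Kenig, Martel and Merle \cite{DKMM} for $k=1$, and by Jendrej and Lawrie \cite[Theorem 1]{JL} for all $k$. We use the following consequence of it. \emph{If a finite energy solution blows up at time $T<\infty$, then there are $N\ge1$, bubbles $\cQ_1,\dots,\cQ_N$ with signs $\iota_j$ and limits $\cQ_j(0)=v_{j-1}$, $\cQ_j(\infty)=v_j$, and continuous scales $\lambda_j(t)>0$, such that as $t\to T$}
\begin{equation}\label{SR}
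\begin{gathered}
\sup_{r\le T-t}\Big|u(t,r)-v_N-\sum_{j=1}^N\Big(\cQ_j\Big(\frac r{\lambda_j(t)}\Big)-v_j\Big)\Big|\to0,\qquad \int_0^{T-t}(\pa_tu)^2\,r\,dr\to0,\\
\lambda_1\ll\lambda_2\ll\dots\ll\lambda_N\ll T-t .
\end{gathered}
\end{equation}

This statement leaves the scales undetermined, and what is known about them comes mostly from constructions. Following Rodnianski and Sterbenz \cite{RS}, Rapha\"el and Rodnianski \cite{RR} found an open set of data near one bubble, containing smooth data, for which
\begin{equation}\label{RRlaw}
\lambda(t)=c_k(1+o(1))\frac{T-t}{|\log(T-t)|^{\frac1{2k-2}}}\qquad(k\ge2).
\end{equation}
For (YM) this law had been predicted in \cite{BOS}. For $k=1$ the stable law of \cite{RR} was sharpened by Kim \cite{Kim}, and Jeong \cite{Jeong} produced a sequence of other rates from smooth data. With data of limited regularity there is much more freedom. Krieger, Schlag and Tataru \cite{KST1,KST2} obtained continua of rates for $k=1$ and for (YM). Jendrej and Krieger \cite{JK} and Krieger and Palacios \cite{KP} built finite time bubble towers for (WM) with $k=2$.

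The closest result valid for general solutions is due to Jendrej, Yin and Zhao \cite{JYZ}: for (WM) with $k\ge2$, the radiation left at the blow up time cannot be in $H^3\times H^2$. It does not give a rate.

\subsection{Statement of the result}

We show that for $k\ge2$ the law \eqref{RRlaw} holds for every singularity coming from smooth data. Set
$$
\kappa=\int_0^\infty(r\cQ')^2\,r\,dr,\qquad
\Gamma=\frac{8k^2}{\kappa}=\begin{cases}\frac{4k^2}{\pi}\sin\frac\pi k&\text{for (WM)},\\ 12&\text{for (YM)},\end{cases}
\qquad c_k=\Big(\frac{4^k}{(2k-2)\Gamma}\Big)^{\frac1{2k-2}} .
$$

\begin{theorem}[Classification of smooth blow up]\label{main}
Consider (WM) with $k\ge2$, or (YM). Let $u$ be a finite energy solution of \eqref{eq} which blows up at time $0<T<\infty$, with decomposition \eqref{SR}. Assume that $(u_0,u_1)$ is of class $C^{k+1}\times C^k$ in a neighborhood of $r=T$. Then the following holds as $t\to T$.

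\noindent{\em (i) Universal blow up speed}:
$$\lambda_N(t)=c_k(1+o(1))\frac{T-t}{|\log(T-t)|^{\frac1{2k-2}}} .$$

\noindent{\em (ii) Alternation of the signs}: $\iota_{j+1}=-\iota_j$ for $1\le j<N$.

\noindent{\em (iii) Laws of the inner scales}: let $1\le j<N$. If $k\ge3$, then
$$\lambda_j(t)=d_j(1+o(1))\frac{T-t}{|\log(T-t)|^{e_j}},\qquad e_j=\frac{1+ke_{j+1}}{k-2},\qquad d_j=\Big(\frac{e_jd_{j+1}^k}{\Gamma}\Big)^{\frac1{k-2}},$$
with $e_N=\frac1{2k-2}$ and $d_N=c_k$. If $k=2$, then for any fixed $t_0$ close to $T$,
$$\log\lambda_j(t)=-\big(\sqrt\Gamma+o(1)\big)\int_{t_0}^t\frac{dt'}{\lambda_{j+1}(t')} .$$

\noindent{\em (iv) Trace on the light cone}:
$$u(t,T-t)-v_N=-\big(4+o(1)\big)\,\iota_N\,(c_k/2)^k\,|\log(T-t)|^{-\frac k{2k-2}} .$$
\end{theorem}

\noindent{\it Comments on the result}

\smallskip
{\it 1. Comparison with \cite{RR}}: There the rate is proved for well prepared data near one bubble. Here the data are arbitrary apart from their regularity. In particular the stable regime has no excited counterpart with a different speed when $k\ge2$. For $k=2$ we find $c_2=\sqrt{\pi/2}$ for (WM), and $c_2=\sqrt{2/3}$ for (YM), the value predicted in \cite{BOS}.

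{\it 2. Role of the hypotheses}: Universality fails for $k=1$ by \cite{Jeong}, and it fails for general finite energy data by \cite{KST2,JK}. Regularity is needed only where the backward cone of the singularity meets $t=0$. We do not claim that $k+1$ derivatives are optimal, and data that are merely in the space $\mathcal H^2$ of \cite{RR} are not covered.

{\it 3. Several bubbles}: The case $N=1$ occurs by \cite{RR}. We do not decide whether $N\ge2$ occurs for smooth data. The theorem gives the only possible signs and scales.

{\it 4. The Yang-Mills case}: The resolution is written out in \cite{JL} for (WM), and a remark after Theorem 1 there states that the same proof gives it for (YM). We take \eqref{SR} from that remark. Nothing else from \cite{JL} enters our proof.

{\it 5. The parabolic problem}: Signs and scales of bubble trees were classified for the equivariant harmonic map heat flow by Kim and Merle \cite{KM} for $k\ge3$; see \cite{JeongKim} for $k=2$. The first order system reached in section \ref{sec:first} is of the type studied in \cite{KM}.

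\subsection{Notations}

Points of space-time are written $z=(t,r)$, and $\Delta=\pa_r^2+r^{-1}\pa_r$. We use the null vector fields $L=\pa_t+\pa_r$ and $\Lb=\pa_t-\pa_r$. Inside the cone $r\le T-t$ we use the variables
$$
\theta=T-t,\qquad\tau=-\log\theta,\qquad\rho=\frac r\theta,\qquad y=\frac{\rho}{1+\sqrt{1-\rho^2}}\in(0,1].
$$
Note that $y\le\rho\le2y$. We let $\Lambda=y\pa_y=\rho\sqrt{1-\rho^2}\,\pa_\rho$, and $\Lambda\cQ(r)=r\cQ'(r)$ for a bubble. A prime on a function of $\tau$ means $d/d\tau$. We fix
$$\alpha=\frac k2+\frac14\in(1,k),\qquad \gamma=\frac\Gamma4=\frac{2k^2}\kappa ,$$
a nonzero function $0\le\chi\in C_c^\infty(\frac12,2)$, and a smooth cut off $\zeta(\rho)$ equal to $1$ for $\rho\le\frac14$ and to $0$ for $\rho\ge\frac12$. Implicit constants may depend on $u$.

\subsection{Strategy of the proof}\mbox{}

\smallskip
{\bf Step 1} The incoming derivative. The quantity $Lu$ is transported along incoming light rays. Regularity of the data therefore gives scale invariant bounds on $L^iu$ up to the singularity, whatever the bubbles do. Integration along characteristics is classical here, see \cite{CT}, and see \cite{KK} for a discussion of regularity across the cone. These bounds exclude incoming radiation from every linear limit of the flow.

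{\bf Step 2} The profile. In the variable $y$, bubbles are exact self-similar solutions; these are the profiles used in \cite{Cote05,RR}. They are singular on the cone $y=1$. We remove the singularity by adding their mirror images under $y\mapsto1/y$. The widest bubble is then attracted by its own image, and this force produces \eqref{RRlaw}.

{\bf Step 3} The remainder. We show that the remainder is pointwise negligible compared with the velocities of the bubbles and the square roots of their interactions. The proof is by rescaling and a Liouville theorem, a scheme familiar from gluing constructions such as \cite{DPW}. It takes the place of the $H^2$ energy estimates of \cite{RR}, and it requires no preparation of the data.

{\bf Step 4} The modulation equations. The parameters $\mu_j\sim\lambda_j/2\theta$ then obey, up to small errors,
$$
\mu_j(\mu_j''-\mu_j')=\gamma(p_{j-1}-p_j),\qquad p_j=\iota_j\iota_{j+1}\Big(\frac{\mu_j}{\mu_{j+1}}\Big)^k,\qquad p_0=0,\quad p_N=-\mu_N^{2k}.
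$$
The doubling argument of \cite{PQS} rules out fast motions, and the remaining system can be integrated.

\smallskip
Section \ref{sec:in} contains the incoming bounds and the statement of the Liouville theorems, which are proved in the Appendix. The profile is built in section \ref{sec:prof} and the solution is decomposed in section \ref{sec:dec}. The remainder is estimated in section \ref{sec:rem}. The modulation equations are derived in section \ref{sec:mod} and integrated in section \ref{sec:ode}.

\section{Incoming derivatives and the linearized flow}\label{sec:in}

From now on $u$ is as in Theorem \ref{main}. For any function $w$,
\begin{equation}\label{null}
\Lb L(r^{1/2}w)=r^{1/2}(\pa_t^2-\Delta)w+\tfrac14r^{-3/2}w .
\end{equation}

\begin{lemma}[Incoming bounds]\label{lem:in}
For $\theta_0>0$ small, the functions $L^iu$, $0\le i\le k+1$, are continuous on $\cC=\{0<r\le\theta\le\theta_0\}$ and satisfy $|r^iL^iu|\lesssim1$ there.
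\end{lemma}

\begin{proof}
The solution is continuous for $r>0$. It is bounded, because the energy controls $\int|g(u)\pa_ru|\,dr$. By \eqref{null}, $\phi=r^{1/2}u$ solves $\Lb L\phi=r^{-3/2}(\frac u4-k^2f(u))$.

Work in the strip $|t+r-T|\le\theta_0$, $0\le t<T$, $r>0$, which contains $\cC$. For $\theta_0$ small, $u$ is $C^{k+1}$ near the initial segment of the strip, by finite speed of propagation. Suppose that the claim holds in the strip for all orders less than $i$. Then $\Lb L^i\phi$ is continuous and $O(r^{-i-1/2})$. Integrating along the incoming ray $t+r={\rm const}$ from $t=0$ shows that $L^i\phi$ is continuous, and that $|L^i\phi|\lesssim1+r^{1/2-i}\lesssim r^{1/2-i}$. This is the claim at order $i$.
\end{proof}

Linear waves with bounds of this type are rigid.

\begin{lemma}[Liouville theorems]\label{lem:liou}
Let $w$ be continuous. Derivatives are taken in the sense of distributions.

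\noindent{\em (a)} Suppose that $(\pa_t^2-\Delta+k^2r^{-2})w=0$ on $\{0<r<-t,\ t<-\frac12\}$, and that $|r^iL^iw|\lesssim|t|^\alpha$ for $0\le i\le k+1$. Then $w=0$.

\noindent{\em (b)} Let $\cQ$ be a bubble and $H=-\Delta+k^2r^{-2}f'(\cQ)$. Suppose that $(\pa_t^2+H)w=0$ on $\RR\times(0,\infty)$, that $|r^iL^iw|\lesssim(1+|z|)^\alpha$ for $0\le i\le k+1$, and that $|\int w(t,r)\chi(r)\frac{dr}r|\lesssim1+|t|$. Then $w=(C_0+C_1t)\Lambda\cQ$ for some constants $C_0,C_1$.
\end{lemma}

\section{Almost self-similar multi-bubble profiles}\label{sec:prof}

In the variables $(\tau,\rho)$, equation \eqref{eq} reads
\begin{equation}\label{eqss}
\rho^2\big(\pa_\tau^2u+2\rho\,\pa_\rho\pa_\tau u+\pa_\tau u\big)=\Lambda^2u-k^2f(u).
\end{equation}
Let $\mu=(\mu_1,\dots,\mu_N)$ with $0<\mu_1<\dots<\mu_N<1$, and set $Q_j(y)=\cQ_j(y/\mu_j)$. The image $Q_{2N+1-j}(y):=Q_j(1/y)$ is a bubble of scale $\mu_{2N+1-j}:=1/\mu_j$ and sign $\iota_{2N+1-j}:=-\iota_j$. Define
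$$
P_\mu(y)=v_N+\sum_{j=1}^N\big(Q_j(y)+Q_j(1/y)-2v_j\big),\qquad\Psi_\mu=\Lambda^2P_\mu-k^2f(P_\mu),
$$
$$
q_j=\min\Big(\frac y{\mu_j},\frac{\mu_j}y\Big)^k,\qquad U_j=\Big(\frac{\mu_j}{\mu_{j+1}}\Big)^k,\qquad p_j=\iota_j\iota_{j+1}U_j ,
$$
with $\mu_0=q_0=U_0=p_0=0$. In particular $U_N=\mu_N^{2k}$ and $p_N=-U_N$.

\begin{lemma}[Estimates on the profile]\label{lem:prof}
The function $P_\mu$ is smooth in $\rho\in(0,1]$. For $0<y\le1$, $i\ge0$ and $j\le N$, uniformly in $\mu$,
\begin{equation}\label{Pbd}
|r^iL^iP_\mu|\lesssim1,\qquad|r^iL^i\pa_{\mu_j}P_\mu|\lesssim\frac{q_j}{\mu_j},\qquad|r^iL^i\Psi_\mu|\lesssim\sum_{l=1}^Nq_lq_{l+1},
\end{equation}
\begin{equation}\label{PQ}
|P_\mu-Q_j|\lesssim\min(1,\mu_{j-1}/y)^k+\min(1,y/\mu_{j+1})^k .
\end{equation}
Moreover, as $\max_lU_l\to0$,
\begin{equation}\label{force}
\int_0^1\Psi_\mu\,\zeta\,\Lambda Q_j\,\frac{dy}y=8k^2(p_j-p_{j-1})+o(U_{j-1}+U_j).
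\end{equation}
\end{lemma}

\begin{proof}
We have $P_\mu=Q_j+\Sigma_j$ with
$$\Sigma_j=\sum_{l<j}\big(Q_l-Q_l(\infty)\big)+\sum_{j<l\le2N}\big(Q_l-Q_l(0)\big),$$
which gives \eqref{PQ}. Also $\Psi_\mu=k^2\big(\sum_{l\le2N}f(Q_l)-f(P_\mu)\big)$. In the region where $q_j$ is the largest of the $q_l$, Taylor's formula gives
\begin{equation}\label{Psi}
\Psi_\mu=k^2\big(1-f'(Q_j)\big)\Sigma_j+O(q_{j-1}^2+q_{j+1}^2).
\end{equation}
There $1-f'(Q_j)=O(q_j)$ and $\Sigma_j=O(q_{j-1}+q_{j+1})$, and all these bounds are stable under $\Lambda$. This proves \eqref{Pbd} with $\Lambda^i$ in place of $r^iL^i$; the first two bounds are immediate from \eqref{tails}.

On functions of $\rho$ we have $rL=(1+\rho)\rho\pa_\rho$, so \eqref{Pbd} follows away from $\rho=1$. The functions $P_\mu$, $\pa_{\mu_j}P_\mu$ and $\Psi_\mu$ are even in $\log y$, and $1/\rho=\cosh(\log y)$. Hence they are smooth in $\rho$ up to $\rho=1$, where $i$ derivatives in $\rho$ are controlled by $2i$ derivatives in $\log y$. This completes \eqref{Pbd}.

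For \eqref{force}, note that $q_lq_{l+1}\le U_l\min(1,y/\mu_l,\mu_{l+1}/y)^{2k}$. So the region $y/\mu_j\notin[A^{-1},A]$ contributes at most $C(A^{-k}+o(1))(U_{j-1}+U_j)$. For $y/\mu_j\in[A^{-1},A]$ we use \eqref{Psi}, where by \eqref{tails}
$$\Sigma_j=2\iota_{j+1}U_j(y/\mu_j)^k-2\iota_{j-1}U_{j-1}(y/\mu_j)^{-k}+o(U_{j-1}+U_j).$$
Finally $\Lambda^3\cQ=k^2f'(\cQ)\Lambda\cQ$, so that
$$
\int_0^\infty k^2\big(1-f'(\cQ)\big)\Lambda\cQ\,y^{\pm k}\frac{dy}y=-\Big[y^{\pm k}\big(\Lambda^2\cQ\mp k\Lambda\cQ\big)\Big]_0^\infty=4k^2\iota .
$$
Letting $A\to\infty$ gives \eqref{force}.
\end{proof}

\section{Decomposition of the solution in the light cone}\label{sec:dec}

We view $u$ as a function of $(\tau,y)$. By \eqref{SR}, $u(\tau,\frac{\lambda_j}{2\theta}y)\to\cQ_j(y)$ locally uniformly. Since $\Lambda\cQ_j$ has a fixed sign, the implicit function theorem gives, for large $\tau$, a unique $\mu_j(\tau)=(1+o(1))\lambda_j/2\theta$ such that
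\begin{equation}\label{orth}
\int\big(u(\tau,\mu_jy)-\cQ_j(y)\big)\chi(y)\frac{dy}y=0 .
\end{equation}
It is of class $C^1$, and
\begin{equation}\label{mudot}
\frac{\mu_j'}{\mu_j}\int(\Lambda u)(\tau,\mu_jy)\chi(y)\frac{dy}y=-\int(\pa_\tau u)(\tau,\mu_jy)\chi(y)\frac{dy}y .
\end{equation}
The integral on the left tends to $\int\Lambda\cQ_j\,\chi\frac{dy}y\ne0$. As $\pa_\tau=\theta\pa_t-r\pa_r$, we get $|\mu_j'|\lesssim\|\pa_tu\|_{L^2(r\le\theta)}+\mu_j$.

Decrease $\theta_0$ so that the $\mu_j$ are defined and ordered for $\tau\ge\tau_0:=-\log\theta_0$. We write
$$u=P+\e,\qquad P=P_{\mu(\tau)} .$$
We denote by $P^{\tau_1}$ and $\Psi^{\tau_1}$ the functions of $\rho$ obtained by freezing $\mu=\mu(\tau_1)$. Then $|\e|+r|L\e|$ is bounded on $\cC$, and
\begin{equation}\label{small}
\sum_{j\le N}\big(|\mu_j'|+U_j\big)+\sup_{0<y\le1}\big(|\e|+r|L\e|\big)\to0\qquad\text{as }\tau\to\infty .
\end{equation}
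Only the term $rL\e$ needs an argument. Consider the outgoing null segment of length $r_1/2$ that ends at $z_1\in\cC$. Along it $\tau$ varies by $O(\rho)$, while $\rho|\pa_\tau P|\lesssim\sum|\mu_j'|$ by \eqref{Pbd}. So $u-P^{\tau_1}=o(1)$ on the segment. Since $r^2L^2(u-P^{\tau_1})$ is bounded, interpolation gives $rL(u-P^{\tau_1})=o(1)$. It remains to note that $rL\e=rL(u-P^{\tau_1})-\rho\pa_\tau P$ at $z_1$.

\section{Pointwise control of the remainder}\label{sec:rem}

The main estimate says that $\e$ is negligible compared with any slowly varying weight that dominates the motion of the bubbles.

\begin{definition}
A sequence of positive continuous functions $W_n$ on $\cC$ is admissible if the following holds, with constants independent of $n$.
\begin{itemize}
\item[(W1)] $W_n(z')\lesssim(1+|z'-z|/r)^\alpha\,W_n(z)$ for all $z,z'\in\cC$ with $\theta'\ge\theta/2$.
\item[(W2)] $\inf_{\cC}W_n>0$ for each $n$, and $\inf_{\theta\ge\delta}W_n\to\infty$ for each $\delta>0$.
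\item[(W3)] There is $A_n\to\infty$ such that for all $j\le N$ and $\tau\ge\tau_0$,
$$U_j(\tau)^{1/2}+\sup_{|\tau'-\tau|\le A_n\mu_j(\tau)}|\mu_j'(\tau')|\lesssim W_n\big|_{(\tau,\ y=\mu_j(\tau))} .$$
\end{itemize}
\end{definition}

\begin{proposition}[Weighted bound]\label{prop:key}
If $(W_n)$ is admissible, then
$$K_n:=\sup_{\cC}\frac{|\e|+r|L\e|}{W_n}\to0 .$$
\end{proposition}

\begin{proof}
Each $K_n$ is finite by (W2). Suppose that $K_n\ge c>0$ along a subsequence. The weights $K_nW_n$ are again admissible, so we may assume $K_n=1$. We may also assume $W_n\ge1$ for $\theta\ge\theta_0/4$.

\step{1}{The source terms.}

By (W1), the value of $W_n$ at $(\tau,\mu_j)$ is at most $C\max(1,\mu_j/y)^\alpha$ times its value at $(\tau,y)$. Since $\alpha<k$ and $k\ge2$, (W3) gives on $\cC$
\begin{equation}\label{src}
\rho\,|\mu_j'|\frac{q_j}{\mu_j}\lesssim\min\Big(\frac y{\mu_j},\frac{\mu_j}y\Big)W_n,\qquad q_jq_{j+1}\lesssim U_j^{1/2}\,W_n .
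\end{equation}
In particular $\rho|\pa_\tau P|\lesssim W_n$.

\step{2}{Higher incoming derivatives.}

We claim that at every $z_1\in\cC$,
\begin{equation}\label{high}
|r^iL^i(u-P^{\tau_1})|(z_1)\lesssim W_n(z_1),\qquad0\le i\le k+1 .
\end{equation}
If $\theta_1\ge\theta_0/4$, this follows from Lemma \ref{lem:in} and \eqref{Pbd}. Otherwise use the null coordinates $a=\theta-r$ and $b=\theta+r$. Let $\Omega\subset\cC$ be the union of the outgoing segments
$$I_b=\{\theta+r=b,\ \ 0\le a-a_1\le(b-a_1)/3\},\qquad b_1\le b\le\theta_0 .$$
On $I_b$, the radius $r$ is comparable to the length of $I_b$, and we have $r\ge\frac23r_1$ and $0\le\theta-\theta_1\le2r$. The backward incoming ray from a point of $\Omega$ stays in $\Omega$ until it meets $I_{\theta_0}$.

Put $w=u-P^{\tau_1}$ and $\widetilde W=(r/r_1)^\alpha W_n(z_1)$. By (W1), $W_n\lesssim\widetilde W$ on $\Omega$. We first show that
\begin{equation}\label{wbd}
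|w|+|r^iL^i\Psi^{\tau_1}|\lesssim\widetilde W\qquad\text{on }\Omega,\quad 0\le i\le k .
\end{equation}
Fix $z\in\Omega$, and consider the points $z'$ with the same $\rho$ and with $\theta_1\le\theta'\le\theta$. They satisfy $\theta'-\theta_1\le2r'$, hence $W_n(z')\lesssim(1+r'/r_1)^\alpha W_n(z_1)$. Taking $\theta'=\theta_1$ and using \eqref{Pbd} and \eqref{src} bounds $\Psi^{\tau_1}$ and its derivatives. Next,
$$
|P-P^{\tau_1}|(z)\lesssim W_n(z_1)\int_{\theta_1}^\theta\Big(1+\frac{r'}{r_1}\Big)^\alpha\frac{d\theta'}{r'}\lesssim\widetilde W(z).
$$
Indeed, if $\rho\le\frac14$ then $r/2\le r'\le r$, while if $\rho\ge\frac14$ then $r'\ge r_1/4$ and $d\theta'\le4\,dr'$. Since $|\e|\le W_n$, \eqref{wbd} follows.

By \eqref{null} and \eqref{eqss}, $\phi=r^{1/2}w$ solves
\begin{equation}\label{phieq}
\Lb L\phi=r^{-3/2}\Big(\big(\tfrac14-k^2V\big)w+\Psi^{\tau_1}\Big),\qquad V=\int_0^1f'(P^{\tau_1}+sw)\,ds .
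\end{equation}
Here $|r^iL^iV|\lesssim1$ for $i\le k+1$, by Lemma \ref{lem:in} and \eqref{Pbd}. Let
$$N_i=\sup_\Omega\ r^{i-1/2}|L^i\phi|\big/\widetilde W .$$
These numbers are finite, and $N_0\lesssim1$. Applying $L^k$ to \eqref{phieq} gives
$$|\Lb L^{k+1}\phi|\lesssim\Big(1+\sum_{i\le k}N_i\Big)r^{-k-3/2}\widetilde W .$$
On $I_{\theta_0}$ we have $\widetilde W\gtrsim W_n\ge1$, so that $|L^{k+1}\phi|\lesssim r^{-k-1/2}\widetilde W$ there by Lemma \ref{lem:in}. We integrate along incoming rays from $I_{\theta_0}$. As $\alpha<k+\frac12$, we obtain $N_{k+1}\lesssim1+\sum_{i\le k}N_i$.

On the other hand, interpolation on each segment $I_b$ gives $N_i\le\delta N_{k+1}+C_\delta N_0$ for $i\le k$ and any $\delta>0$. Hence all the $N_i$ are bounded, which proves \eqref{high}.

\step{3}{Rescaling.}

Choose $z_n$ with $(|\e|+r|L\e|)(z_n)\ge\frac12\eta_n$, where $\eta_n=W_n(z_n)$. By (W2), $\tau_n\to\infty$. Along a subsequence one of three cases occurs.
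\begin{itemize}
\item[(I)] $y_n/\mu_j(\tau_n)$ has a limit in $(0,\infty)$ for some $j\le N$. We move the origin to $(t_n,0)$ and take $2\theta_n\mu_j(\tau_n)$ as unit of length.
\item[(II)] $y_n\to0$, and each $y_n/\mu_l(\tau_n)$ tends to $0$ or $\infty$. We move the origin to $(t_n,0)$ and take $r_n$ as unit of length.
\item[(III)] $y_n$ has a positive limit. We move the origin to $(T,0)$ and take $\theta_n$ as unit of length.
\end{itemize}
We keep the notation $z=(t,r)$ for the new coordinates. The limit domain is $\mathcal D=\RR\times(0,\infty)$ in cases (I) and (II), and $\mathcal D=\{0<r\le-t,\ t\le-\frac12\}$ in case (III). The points $z_n$ stay in a compact subset of $\mathcal D$. Until the end of the proof, $o(1)$ is uniform on compact subsets of $\mathcal D$. Bounds hold on each such subset for $n$ large, with constants independent of the subset.

By (W1), $W_n\lesssim\eta_n(1+|z|)^\alpha$. Define
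$$\e_n=\e/\eta_n,\qquad w_n=(u-P^{\tau_n})/\eta_n .$$
On compact sets $|\tau-\tau_n|=O(y_n)$, so $\mu_l(\tau)-\mu_l(\tau_n)=o(y_n)$ by \eqref{small}. Thus $y/\mu_l\to0$ or $\infty$ for every $l$, except for $l=j$ in case (I). By \eqref{Pbd} and \eqref{src}, the motion of these bubbles contributes $o(\eta_n)$ to $\rho\pa_\tau P$, to $P-P^{\tau_n}$, and to the $L$ derivatives of $P^{\tau_1}-P^{\tau_n}$ with $\tau_1$ frozen at the current time.

In case (I), set $h_n(t)=-\eta_n^{-1}\log(\mu_j(\tau)/\mu_j(\tau_n))$. Then $|dh_n/dt|\lesssim1$ by (W3) and (W1). In the other cases set $h_n=0$. We obtain
\begin{equation}\label{wn}
w_n-\e_n=h_n\Lambda\cQ_j+o(1),\qquad L(w_n-\e_n)=L(h_n\Lambda\cQ_j)+o(1).
\end{equation}
Apply \eqref{high} at each point. Changing the frozen time from $\tau_1$ to $\tau_n$ costs $O(|t|)+o(1)$, and $\alpha>1$. Hence
\begin{equation}\label{wnbd}
|r^iL^iw_n|\lesssim(1+|z|)^\alpha,\qquad0\le i\le k+1 .
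\end{equation}

\step{4}{Compactness.}

Let $\phi_n=r^{1/2}w_n$. By \eqref{wnbd} and \eqref{phieq}, both null derivatives of $L\phi_n$ are locally bounded. So $L\phi_n$ converges locally uniformly along a subsequence.

Now integrate $L\phi_n$ along the backward outgoing ray from $z$ down to radius $\delta$. The boundary term is $O(\delta^{1/2}(1+|z|)^\alpha)$ by \eqref{wnbd}, and $\delta$ is arbitrary. Hence $\phi_n$ is locally uniformly Cauchy. We conclude that $w_n\to w$ and $Lw_n\to Lw$ locally uniformly on $\mathcal D$, and that $w$ obeys \eqref{wnbd}.

In \eqref{phieq} we have $\Psi^{\tau_n}=o(\eta_n)$ by \eqref{src}. By \eqref{small}, $V\to f'(\cQ_j)$ in case (I) and $V\to1$ otherwise. So $w$ solves the corresponding linear equation of Lemma \ref{lem:liou}.

\step{5}{Conclusion.}

In case (III), Lemma \ref{lem:liou}(a) gives $w=0$. The same holds in case (II), by applying the lemma in every backward cone.

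In case (I), write $\pa_\tau u=\pa_\tau(u-P^{\tau_n})$ in \eqref{mudot}. In the original variables $\pa_\tau=\theta L-(1+\rho)\pa_\rho$, and we integrate the $\pa_\rho$ term by parts. This expresses $dh_n/dt$ through integrals of $w_n$ and $Lw_n$, so $h_n\to h$ in $C^1_{loc}$, with $|h(t)|\lesssim|t|$. By \eqref{orth}, \eqref{PQ} and \eqref{src},
$$\int\e(\tau,\mu_jy)\chi(y)\frac{dy}y=O(U_{j-1}+U_j)=o(\eta_n).$$
Therefore $\int(w-h\Lambda\cQ_j)\chi\frac{dr}r=0$ for all $t$. Lemma \ref{lem:liou}(b) applies, and this identity then forces $w=h\Lambda\cQ_j$.

In all three cases \eqref{wn} gives $|\e_n|+r|L\e_n|=o(1)$, which contradicts the choice of $z_n$.
\end{proof}

\section{The modulation equations}\label{sec:mod}

Let $\delta_j=\sum_{l\le j}\big(|\mu_l'|+U_l^{1/2}\big)$, with $\delta_0=0$.

\begin{definition}
Let $\tau_n\to\infty$ and $0<D_n\to0$. The sequence $(\tau_n,D_n)$ is adapted to $j\le N$ if one of the following holds.
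\begin{itemize}
\item[(A)] $R_n:=\mu_j(\tau_n)D_n^{-2/k}\lesssim1$, and $\delta_j(\tau)\lesssim D_n$ for $|\tau-\tau_n|\le R_n$.
\item[(B)] $j=N$, $D_ne^{\tau_n/2}\to\infty$, and $\delta_N(\tau)\lesssim D_ne^{|\tau-\tau_n|/2}$ for all $\tau\ge\tau_0$.
\end{itemize}
\end{definition}

In case (A), the bound $U_j\lesssim D_n^2$ means $R_n\lesssim\mu_{j+1}(\tau_n)$. So the condition $R_n\lesssim1$ is automatic if $j<N$.

\begin{proposition}[Modulation equations]\label{prop:mod}
There are $C^1$ functions $\xi_j(\tau)$ and $M_j(\tau)$ with the following property. If $(\tau_n,D_n)$ is adapted to $j$, then at $\tau=\tau_n$, with $D=D_n$,
\begin{equation}\label{mod1}
\xi_j=\mu_j'+o(D),\qquad\xi_j'=\xi_j+\gamma\frac{p_{j-1}-p_j}{\mu_j}+o\Big(D+\frac{D^2}{\mu_j}\Big),
\end{equation}
\begin{equation}\label{mod2}
M_j=(1+o(1))\mu_j^2+O(\mu_jD),\qquad M_j'=2\gamma(p_j-p_{j-1})+o(D^2)+O(|\mu_j'|D).
\end{equation}
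In case (B) we also have $\sup_y|\e(\tau_n,y)|=o(D)$.
\end{proposition}

\begin{proof}
\step{1}{Choice of the weights.}

In case (A), take
$$W_n=D_n+\Big(\frac{r+|t-t_n|}{\theta_nR_n}\Big)^\alpha .$$
Conditions (W1) and (W2) are clear, and (W3) is trivial at points where $W_n\gtrsim1$. Suppose then that $r+|t-t_n|\le c\,\theta_nR_n$ at the point $(\tau,\mu_l(\tau))$, with $c$ a small constant. Then $|\tau-\tau_n|\le R_n/2$ and $\mu_l(\tau)\lesssim cR_n$. If $j<N$, we have $\mu_{j+1}(\tau)\gtrsim R_n$ by \eqref{small}. So $l\le j$ in any case. Hence $\mu_l(\tau)\le\mu_j(\tau_n)+CD_nR_n=o(R_n)$, and (W3) follows from (A).

In case (B), take $W_n=D_ne^{|\tau-\tau_n|/2}$. Condition (W1) holds because $\theta'/\theta\le1+|z'-z|/r$, and (W2) is clear. On the set $\{W_n\le1\}$, $\mu_N$ tends to zero uniformly. We choose $A_n\to\infty$ with $A_n\mu_N\le1$ on this set, and (W3) follows from (B).

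We now work at $\tau=\tau_n$ and drop the index $n$. Set
$$
\Theta=D+\min(1,\mu_{j-1}/y)^k+\begin{cases}\min(1,y/R)^\alpha&\text{in case (A)},\\0&\text{in case (B)}.\end{cases}
$$
Proposition \ref{prop:key} gives the last assertion of the statement. Together with \eqref{small} and \eqref{PQ}, it also gives
\begin{equation}\label{Th1}
|\e|+r|L\e|=o(\Theta),\qquad|P-Q_j|\lesssim\Theta .
\end{equation}
We claim that
\begin{equation}\label{Th2}
\int_0^1\Theta\,q_j\,dy\lesssim\mu_jD,\qquad\int_0^1\Theta^2q_j\frac{dy}y\lesssim D^2 .
\end{equation}
For the term $D$ this is clear. The second term of $\Theta$ contributes $O(\mu_jU_{j-1})$ and $O(U_{j-1})$. The third equals $D(y/\mu_j)^{k/2}\varphi(y/R)$, where $\varphi(s)=\min(s^{1/4},s^{-k/2})$ is bounded and integrable for $ds/s$. Since $k\ge2$, both $(y/\mu_j)^{k/2+1}q_j$ and $(y/\mu_j)^kq_j$ are at most $1$, and \eqref{Th2} follows.

\step{2}{The momentum.}

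Write $(X,Y)=\int_0^1XY\,d\rho$, and define
$$
Z_j=\frac{\rho\,\zeta}{\sqrt{1-\rho^2}}\Lambda Q_j,\qquad Y_j=Z_j+2\rho\pa_\rho Z_j,\qquad\Pi_j=(\pa_\tau u,Z_j).
$$
Integrate \eqref{eqss} against $\zeta\Lambda Q_j\,dy/y$. No boundary term appears at the origin, since the energy is finite. We find that $\Pi_j$ is $C^1$ and that
\begin{equation}\label{Pi}
\Pi_j'=(\pa_\tau u,\pa_\tau Z_j)+(\pa_\tau u,Y_j)+F_j,\qquad F_j=\int\big(\Lambda^2u-k^2f(u)\big)\zeta\Lambda Q_j\frac{dy}y .
\end{equation}
Let $X$ be one of $Z_j$, $Y_j$, $\mu_j\pa_{\mu_j}Z_j$. Then $|X|+|\rho\pa_\rho X|\lesssim\rho\,q_j$. We claim that in each case
\begin{equation}\label{uX}
(\pa_\tau u,X)=-4\kappa\mu_j\mu_j'+o(\mu_jD).
\end{equation}
The main term is $(\pa_\tau Q_j,X)=-(4\kappa+o(1))\mu_j\mu_j'$. This follows by dominated convergence from $\rho\sim2y$ and $\int\Lambda\cQ\,\Lambda^2\cQ\,y\,dy=-\kappa$. The image of $Q_j$ contributes $O(D\mu_j^{2k-1})$.

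A bubble $l\ne j$ contributes, together with its image, at most $C|\mu_l'|\int(y/\mu_l)q_lq_j\,dy$. For $l<j$ this is $O(D\mu_l)=o(\mu_jD)$. For $l>j$ we have $(y/\mu_l)q_l\lesssim\Theta$ and $\mu_l'=o(1)$, so it is $o(\mu_jD)$ by \eqref{Th2}.

Finally, write $\pa_\tau\e=\theta L\e-(1+\rho)\pa_\rho\e$ and integrate by parts. By \eqref{Th1} and \eqref{Th2},
$$|(\pa_\tau\e,X)|\lesssim\int\big(r|L\e|+|\e|\big)q_j\,d\rho=o(\mu_jD).$$
This proves \eqref{uX}.

\step{3}{The force.}

By \eqref{Th1},
$$\Lambda^2u-k^2f(u)=\Psi_\mu+\big(\Lambda^2-k^2f'(Q_j)\big)\e+o(\Theta^2).$$
The operator $\Lambda^2-k^2f'(Q_j)$ annihilates $\Lambda Q_j$. After integration by parts, the linear term therefore contributes to $F_j$ only through derivatives of $\zeta$, and this contribution is $O(\mu_j^k\sup_y|\e|)$. In case (A), $\mu_j^k=R^kD^2\lesssim D^2$ and $\e=o(1)$. In case (B), $\mu_N^k\lesssim D$ and $\e=o(D)$. With \eqref{force} and \eqref{Th2} we get in both cases
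\begin{equation}\label{F}
F_j=8k^2(p_j-p_{j-1})+o(D^2).
\end{equation}

\step{4}{Conclusion.}

Let $\xi_j=-\Pi_j/(4\kappa\mu_j)$. Then \eqref{uX} gives $\xi_j=\mu_j'+o(D)$. By \eqref{Pi} and \eqref{uX},
$$\xi_j'=\frac{(\mu_j')^2-\xi_j\mu_j'}{\mu_j}+\mu_j'-\frac{F_j}{4\kappa\mu_j}+o\Big(D+\frac{D^2}{\mu_j}\Big),$$
and \eqref{mod1} follows from \eqref{F}.

The number $(\pa_{\mu_j}Q_j,Y_j)=-(4\kappa+o(1))\mu_j$ is a function of $\mu_j$ alone. Let $G(\mu_j)=-(2\kappa+o(1))\mu_j^2$ be its primitive vanishing at $0$, and define
$$2\kappa M_j=\Pi_j-G(\mu_j)-(u-Q_j,Y_j).$$
By \eqref{Pi},
$$2\kappa M_j'=F_j+\frac{\mu_j'}{\mu_j}\Big[(\pa_\tau u,\mu_j\pa_{\mu_j}Z_j)-(u-Q_j,\mu_j\pa_{\mu_j}Y_j)\Big].$$
By \eqref{Th1}, \eqref{Th2} and \eqref{uX}, the quantities $\Pi_j$, $(u-Q_j,Y_j)$ and the bracket are all $O(\mu_jD)$. This gives \eqref{mod2}.
\end{proof}

\section{Sharp laws for the scales}\label{sec:ode}

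Two elementary facts will be used several times.

{\it Doubling} (see \cite{PQS}). Let $\nu>0$ be continuous on an interval containing all $\tau$ with $|\tau-\bar\tau|\le2n/\nu(\bar\tau)$. Then one such point $\tau_*$ satisfies
$$\nu(\tau_*)\ge\nu(\bar\tau)\qquad\text{and}\qquad\nu(\tau)\le2\nu(\tau_*)\ \text{ for }|\tau-\tau_*|\le n/\nu(\tau_*).$$
To see this, start from $\bar\tau$ and move to a point that violates the second condition, as long as there is one. Each move doubles $\nu$, so the total displacement is less than $2n/\nu(\bar\tau)$ and the process stops.

{\it Scalar equations}. Let $x$ be bounded and satisfy $dx/ds=F(x)+o(1)$ as $s\to\infty$, with $F$ a nonzero polynomial. Then $x$ converges to a zero of $F$. Indeed, for large $s$, a level at which $F\neq0$ can be crossed in one direction only.

\subsection{Exclusion of fast motions}

Let $\nu_j=(|\mu_j'|+U_j^{1/2})/\mu_j$. Put $J=1$ if $k\ge3$ and $J=N$ if $k=2$.

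\begin{proposition}\label{prop:slow}
We have $\nu_j\to0$ for $J\le j\le N$. If $k=2$, then $\delta_{N-1}\lesssim e^{-c/\mu_N}$ for some $c>0$, and
\begin{equation}\label{k2}
\iota_{j+1}=-\iota_j,\qquad\mu_{j+1}\frac{\mu_j'}{\mu_j}\to-\sqrt\gamma\qquad\text{for }j<N .
\end{equation}
\end{proposition}

\begin{proof}
\step{1}{A limit equation.}

Let $\tau_n\to\infty$ and $\omega_n\ge1$. We say that an estimate holds \emph{on the windows} if it holds at the times $\tau_n+s/\omega_n$, locally uniformly in $s\in\RR$, as $n\to\infty$. Fix $j$ and assume that
\begin{equation}\label{win}
D_n:=\omega_n\mu_j(\tau_n)\to0,\qquad\nu_j\le C\omega_n\ \text{ and }\ \delta_{j-1}=o(D_n)\ \text{ on the windows},
\end{equation}
with $C$ independent of $s$. Then $\mu_j$ is comparable to $\mu_j(\tau_n)$ on each window, and $\mu_jD_n^{-2/k}\lesssim1/\omega_n$. So (A) holds, and \eqref{mod1} is valid on the windows with $D=D_n$.

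Assume in addition one of the following:
\begin{itemize}
\item[(1)] $U_j=o(D_n^2)$ on the windows. This is automatic for $j=N$.
\item[(2)] $k\ge3$, $j<N$, and $\nu_{j+1}=o(\omega_n)$ on the windows.
\end{itemize}
We claim that on the windows
\begin{equation}\label{claim}
U_j=o(D_n^2),\qquad\text{and}\qquad\nu_j=o(\omega_n)\ \text{ if }\omega_n\to\infty .
\end{equation}
By \eqref{mod1}, along a subsequence the functions $\mu_j(\tau_n+s/\omega_n)/\mu_j(\tau_n)$ converge in $C^1_{loc}(\RR)$ to a positive solution of
$$\ddot m-\beta\dot m=\pm c\,m^{k-1},\qquad\beta=\lim\frac1{\omega_n},\qquad c=\gamma\lim\frac{U_j(\tau_n)}{D_n^2} .$$
Under (1), $c=0$. Under (2), the bound $\nu_j\le C\omega_n$ gives $|\dot m|\le Cm$ and $c\,m^{k-2}\le\gamma C^2$.

Suppose that $c>0$. Then $m$ and $\dot m$ are bounded, so $\dot m-\beta m$ is bounded and strictly monotone, and $m^{k-1}$ is integrable. It follows that $m$ and $\dot m$ tend to $0$ at $\pm\infty$, which contradicts the strict monotonicity. Hence $c=0$. If moreover $\beta=0$, then $m$ is affine and positive on $\RR$, hence constant. This proves \eqref{claim}.

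\step{2}{The case $k\ge3$.}

Suppose that $\nu=\max_j\nu_j$ is unbounded. By doubling, there are $\tau_n\to\infty$ with $\omega_n:=\nu(\tau_n)\to\infty$ and $\nu\le2\omega_n$ on the windows. Passing to subsequences, we show by descending induction on $j$ that $\nu_j=o(\omega_n)$ on the windows.

If $\omega_n\mu_j(\tau_n)$ is bounded below, this follows from $\mu_j\nu_j\to0$. If it tends to zero, then \eqref{win} holds because $\delta_{j-1}\lesssim\omega_n\mu_{j-1}$, and we use \eqref{claim}. The conclusion contradicts $\nu(\tau_n)=\omega_n$. So $\nu$ is bounded.

Now \eqref{win} holds with $\omega_n=1$ along every sequence $\tau_n\to\infty$. We argue again by descending induction. If $j=N$ or $\nu_{j+1}\to0$, then \eqref{claim} gives $U_j=o(\mu_j^2)$. By \eqref{mod1} with $D=\mu_j$, the bounded function $x=\xi_j/\mu_j$ satisfies
\begin{equation}\label{ric}
x=\mu_j'/\mu_j+o(1),\qquad x'=x-x^2+o(1).
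\end{equation}
So $x$ tends to $0$ or to $1$. The second limit is excluded since $\mu_j\to0$. Hence $\nu_j\to0$.

\step{3}{The case $k=2$.}

Here we use ascending induction. Let $j\le N$, and assume \eqref{k2} for all indices $l<j$. Then $\delta_{j-1}\lesssim\sum_{l<j}\mu_l/\mu_{l+1}$. Since $\mu_{l+1}'\to0$, for large $\tau$ we have
$$\big(\log(\mu_l/\mu_{l+1})\big)'\le-c/\mu_{l+1}\le-c/\mu_j .$$
Suppose that $\omega_n\ge1$, that $D_n=\omega_n\mu_j(\tau_n)\to0$, and that $\nu_j\le C\omega_n$ on the windows. Integrating the last inequality over a time $1/\omega_n$ gives, on each window and for some $c'>0$,
\begin{equation}\label{expo}
\delta_{j-1}\lesssim e^{-c'/D_n}.
\end{equation}
So \eqref{win} holds.

Let $\ell=\mu_{j+1}$ if $j<N$ and $\ell=1$ if $j=N$. Then $\ell'\to0$ and $U_j^{1/2}\le\mu_j/\ell$. Suppose that $\ell\nu_j$ is unbounded. Apply the doubling argument to $\nu_j$, starting from points where $\ell\nu_j\ge n^2$. It gives $\tau_n\to\infty$ and $\omega_n=\nu_j(\tau_n)$ such that $\omega_n\ell(\tau_n)\to\infty$ and $\nu_j\le2\omega_n$ on the windows. Then $D_n\to0$ by \eqref{small}, and condition (1) holds. So \eqref{claim} contradicts $\nu_j(\tau_n)=\omega_n$.

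Hence $\nu_j\lesssim1/\ell$. Now \eqref{win} holds along every sequence with $\omega_n=1/\ell(\tau_n)$, and \eqref{mod1} is valid with $D=\mu_j/\ell$.

If $j<N$, the bounded function $x=\ell\,\xi_j/\mu_j$ therefore satisfies
$$x=\ell\mu_j'/\mu_j+o(1),\qquad\ell\,x'=-\gamma\iota_j\iota_{j+1}-x^2+o(1).$$
As $\int^\infty d\tau/\ell=\infty$, we must have $\iota_j\iota_{j+1}=-1$ and $x\to\pm\sqrt\gamma$. The sign is negative because $\mu_j\to0$. This is \eqref{k2} for the index $j$.

If $j=N$, we obtain \eqref{ric}, and hence $\nu_N\to0$. The bound on $\delta_{N-1}$ is \eqref{expo}.
\end{proof}

\subsection{Reduction to a first order system}\label{sec:first}

For $j\ge J$ let $\sigma_j=U_j/\mu_j^2$, and let $\sigma=\max_{j\ge J}\sigma_j$. Thus $\sigma_N=\mu_N^{2k-2}$, and $\sigma_j=\mu_j^{k-2}\mu_{j+1}^{-k}$ for $j<N$.

\begin{proposition}\label{prop:first}
For $J\le j\le N$, as $\tau\to\infty$,
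\begin{equation}\label{first}
M_j=(1+o(1))\mu_j^2,\qquad\tfrac12(\log M_j)'=\gamma\,\iota_j\iota_{j+1}\sigma_j+o(\sigma).
\end{equation}
Moreover $\sup_y|\e|=o(\mu_N\sigma^{1/2})$.
\end{proposition}

\begin{proof}
Let $\nu=\max_{j\ge J}\nu_j$, and define
$$\nu^*(\tau)=\sup_{\tau'\ge\tau_0}e^{-|\tau-\tau'|/4}\nu(\tau').$$
By Proposition \ref{prop:slow}, $\nu^*\to0$. The same proposition shows that $\sigma$ and the $\mu_j$, $j\ge J$, change at most by a factor $Ce^{|\tau-\tau'|/8}$ between any two times $\tau,\tau'$. It also gives $\delta_j\lesssim\mu_j\nu$; when $k=2$ we use here that $\nu\ge\mu_N$.

Set $D=\mu_j\nu^*$. Then $D(\tau')\lesssim e^{3|\tau-\tau'|/8}D(\tau)$. So along any $\tau_n\to\infty$, the sequence $(\tau_n,D(\tau_n))$ is adapted to $j$: through (A) if $j<N$, and through (B) if $j=N$.

Since $D/\mu_j\to0$, \eqref{mod1} gives $\xi_j'-\xi_j=o(D)$. As $\xi_j$ is bounded,
$$\xi_j(\tau)=-\int_\tau^\infty e^{\tau-\tau'}(\xi_j'-\xi_j)(\tau')\,d\tau'=o(D(\tau)).$$
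Hence $\mu_j'=o(D)$, and so $\nu\le\sigma^{1/2}+o(\nu^*)$. It follows that $\nu\le C\sigma^{1/2}+\frac12\nu^*$ for all $\tau\ge\tau_0$. Inserting this in the definition of $\nu^*$ gives $\nu^*\lesssim\sigma^{1/2}$.

Thus $D\lesssim\mu_j\sigma^{1/2}$. Also $p_{j-1}=o(\mu_j^2\sigma)$: for $j>J$ because $U_{j-1}\le\mu_{j-1}^2\sigma$, and for $j=J$ because $p_{j-1}$ is zero or exponentially small. Now \eqref{first} follows from \eqref{mod2}, and the bound on $\e$ from case (B) of Proposition \ref{prop:mod}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $s_j=\iota_j\iota_{j+1}$, so that $s_N=-1$. Redefine $\sigma_j$ and $\sigma$ with $M_j^{1/2}$ in place of $\mu_j$. This changes them by a factor $1+o(1)$, and \eqref{first} becomes
\begin{equation}\label{sys}
\begin{aligned}
(\log\sigma_N)'&=-(2k-2)\gamma\sigma_N+o(\sigma),\\
(\log\sigma_j)'&=(k-2)\gamma s_j\sigma_j-k\gamma s_{j+1}\sigma_{j+1}+o(\sigma),\qquad J\le j<N .
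\end{aligned}
\end{equation}

\step{1}{The bound $\sigma\lesssim1/\tau$.}

Suppose that this bound fails. Apply the doubling argument to $\sigma$, starting from points where $\tau\sigma\ge n^2$. It gives $\tau_n\to\infty$ such that, along a subsequence, the functions $\sigma_j(\tau_n+s/\sigma(\tau_n))/\sigma(\tau_n)$ converge locally uniformly on $\RR$. The limits $x_j$ satisfy $\max_jx_j(0)=1$ and solve \eqref{sys} without the error terms.

Let $j$ be the largest index with $x_j\not\equiv0$. Then $\dot x_j=c\,x_j^2$ with $c\ne0$. This equation has no nonzero solution defined on all of $\RR$, a contradiction.

\step{2}{Integration of the system.}

The functions $X_j=\gamma\tau\sigma_j$ are positive and bounded, and the errors in \eqref{sys} are $o(1/\tau)$. First,
$$\tau X_N'=X_N\big(1-(2k-2)X_N+o(1)\big).$$
Since $X_N$ increases when it is small, it converges to $e_N=\frac1{2k-2}$.

Next let $J\le j<N$, so that $k\ge3$. Assume that $s_{j+1}=-1$ and $X_{j+1}\to e_{j+1}$. Then
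$$\tau X_j'=X_j\big(1+ke_{j+1}+(k-2)s_jX_j+o(1)\big).$$
If $s_j=1$, then $X_j$ is unbounded. Hence $s_j=-1$, and $X_j\to\frac{1+ke_{j+1}}{k-2}=e_j$. Together with \eqref{k2}, this proves (ii). We have also shown that
$$\mu_N^{2k-2}\sim\frac{e_N}{\gamma\tau},\qquad\mu_j^{k-2}\sim\frac{e_j\,\mu_{j+1}^k}{\gamma\tau}\quad(J\le j<N).$$
Since $\lambda_j\sim2\theta\mu_j$ and $\Gamma=4\gamma$, these relations are (i), and (iii) for $k\ge3$.

For $k=2$ and $j<N$, \eqref{k2} gives
$$\frac d{dt}\log\mu_j=-\frac{\sqrt\Gamma+o(1)}{\lambda_{j+1}} .$$
As $|\log\theta|=o\big(\int^tdt'/\lambda_{j+1}\big)$, integration gives (iii).

\step{3}{The trace on the cone.}

By step 2, $\sigma$ is comparable to $\sigma_N$. So $\sup_y|\e|=o(\mu_N^k)$ by Proposition \ref{prop:first}. By \eqref{tails},
$$P_\mu(1)=v_N-(4+o(1))\iota_N\mu_N^k .$$
This gives (iv) and completes the proof of Theorem \ref{main}.\qed

\appendix
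\section{Proof of the Liouville theorems}

\begin{proof}[Proof of Lemma \ref{lem:liou}(a)]
Let $S=t\pa_t+r\pa_r$. It suffices to treat $\int\psi(s)w(e^sz)\,ds$ with $\psi\in C_c^\infty(0,1)$ in place of $w$. So we may assume that
$$|S^l(rL)^iw|\lesssim_l|t|^\alpha\qquad\text{for all }l\ge0,\ \ i\le k+1 .$$
View $v=r^{-k}w$ as a radial function of $x\in\RR^{2k+2}$. It solves the free wave equation in the cone, away from $x=0$. Since $v=O(|x|^{-k})$, the singularity at $x=0$ is removable and $v\in L^2_{loc}$. The same is true of each $S^lv$.

On $\{|x|\le c|t|\}$ with $c<1$, the operator $Kt^{-2}S^2-\pa_t^2+\Delta_x$ is elliptic for $K$ large. Elliptic regularity, applied repeatedly to the functions $S^lv$, shows that $v$ is smooth in the open cone. By scaling it also gives, for $|x|\le|t|/2$ and $t\le-1$,
$$|\nabla_{t,x}^iv|\lesssim|t|^{\alpha-k-i}.$$
For $|t|/4\le|x|<|t|$, the fields $S$ and $rL$ form a frame, so the same bound holds there for $i\le k+1$.

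Each derivative of $v$ of order $k$ thus solves the wave equation and has energy $O(|t|^{2\alpha-2k})$ in the ball $|x|<|t|$. This energy is nonincreasing in $t$, and it tends to $0$ as $t\to-\infty$. So it vanishes, and $v$ is a polynomial. Since $|v|\lesssim|t|^{\alpha-k}\to0$ in an open cone, $v=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:liou}(b)]
Let $\psi$ be a Schwartz function with $\hat\psi\in C_c^\infty(\RR\setminus\{0\})$, and let $\phi=r^{1/2}\psi*_tw$. Its Fourier transform in time is a compactly supported distribution in $\omega$, smooth in $r$. It solves
$$-\pa_r^2\hat\phi+\mathcal V\hat\phi=\omega^2\hat\phi,\qquad\mathcal V=r^{-2}\big(k^2f'(\cQ)-\tfrac14\big).$$
The potential $\mathcal V$ is a symbol of order $-2$ at infinity. For $\omega\neq0$ the equation therefore has the Jost solution $E=e^{i\omega r}h(r,\omega)$, with
$$|\pa_\omega^l\pa_r^i(h-1)|\lesssim r^{-1-i}\qquad\text{for }r\ge1,$$
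locally uniformly in $\omega$. It also has a real solution $\Phi\sim r^{k+1/2}$ at the origin, smooth in $\omega$.

Write $\hat\phi=A_+E+A_-\bar E$. The distributions $A_\pm(\omega)$ are combinations of $\hat\phi$ and $\pa_r\hat\phi$ at $r=1$ with smooth coefficients. So their inverse Fourier transforms are $O((1+|t|)^\alpha)$. Up to a constant factor,
$$
L^{k+1}\phi(s-r,r)=\big\langle A_+,e^{i\omega s}(2i\omega+\pa_r)^{k+1}h\big\rangle+\big\langle A_-,e^{i\omega(s-2r)}\pa_r^{k+1}\bar h\big\rangle .
$$
Fix $s$ and let $r\to\infty$. The left side is $O(r^{\alpha-k-1/2})$ by hypothesis, and the last term is $O(r^{\alpha-k-2})$. Hence $\langle A_+,e^{i\omega s}\omega^{k+1}\rangle=0$ for all $s$, and so $A_+=0$.

The Wronskian of $\hat\phi$ and $\Phi$ does not depend on $r$. As $r\to0$ we have $\phi=O(r^{1/2})$ and $\pa_r\phi=L\phi-\pa_t\phi=O(r^{-1/2})$, so this Wronskian is zero. The Wronskian of $\bar E$ and $\Phi$ never vanishes, because $\Phi$ is real and $E,\bar E$ are independent. Hence $A_-=0$ too, and $\phi=0$.

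The time frequencies of $w$ are thus supported at the origin. So $w=\sum_{i\le d}t^iw_i(r)$ with $d\le\alpha$, and each $w_i$ is bounded near $r=0$. The leading coefficient solves $Hw_d=0$. It is therefore a multiple of $\Lambda\cQ$, since the other solutions grow like $r^{-k}$ at the origin. As $\int\Lambda\cQ\,\chi\frac{dr}r\ne0$, the last hypothesis gives $d\le1$. Then $Hw_0=Hw_1=0$, and the lemma follows.
\end{proof}

\end{document}
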